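\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Holonomic rank and meromorphic solutions of differential-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\U{{\mathbf U}}
\def\PP{{\mathcal P}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that every linear differential-difference system of finite holonomic rank $r$ has exactly $r$ independent solutions that are meromorphic on the whole space of the shifted variables. The number of variables is arbitrary. The coefficients may be rational, trigonometric or elliptic, provided that no nonzero multiple of the step is a period. For difference systems we give the solutions by a convergent series, with the optimal bound on their order of growth.
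\end{abstract}

\section{Introduction}

This paper shows that the holonomic rank of a differential-difference system counts its analytic solutions, and constructs these solutions.

For differential equations, the equality of the rank and the number of solutions comes from Cauchy's local existence theorem. A difference equation relates values at distant points, so its solutions have to be constructed globally. The basic problem is to find an invertible meromorphic matrix $Y$ on $\C^d$ with
\begin{equation}\label{eq:intro}
Y(s+e_i)=M_{e_i}(s)Y(s),\qquad i=1,\ldots,d,
\end{equation}
where the $M_{e_i}$ are given compatible matrices and $e_1,\ldots,e_d$ are the unit vectors.

The case $d=1$ is classical. Birkhoff \cite{Bi} treated generic rational systems, and Praagman \cite{Pr} proved existence for arbitrary meromorphic coefficients, without control of growth. Whittaker \cite{Wh} showed that a first order scalar equation with a coefficient of order $\rho$ has a solution of order at most $\rho+1$. For higher order equations, Chiang and Ruijsenaars \cite{CR} obtained this bound for solutions that are assumed to satisfy it in a strip. Lower bounds were proved by Chiang and Feng \cite{CF}.

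For $d\ge2$ the analogue of Praagman's theorem is false (Example~\ref{ex:fail}), and the existence theorems known to us concern special classes. Rational systems of rank one are solved by gamma functions, by the Ore--Sato theorem (see \cite{AP}). Aomoto \cite{Ao} extended Birkhoff's construction under assumptions at infinity. The algebraic theory of rational systems was developed by Loeser and Sabbah \cite{LS,Sa}. Ohara and Takayama \cite{OT} introduced the ${\mathcal A}$-hypergeometric differential-difference system. They proved that its rank is the normalized volume $\vol(A)$, and gave $\vol(A)$ series solutions converging on an open set. For the commuting difference operators of Ruijsenaars \cite{Ru}, joint eigenfunctions have been constructed by integrals in the hyperbolic case \cite{HR}, and by perturbation in a small nome in the elliptic case \cite{LNS}.

Our main result, Theorem~\ref{th:main}, applies to \emph{every} system of finite rank with rational, trigonometric or elliptic coefficients. It says that the rank is the dimension of the space of meromorphic solutions over the field of periodic functions. No regularity, genericity or Diophantine condition is imposed. We only assume that no nonzero integer is a period of the coefficient field, and for $d\ge2$ this assumption is necessary. The second main result, Theorem~\ref{th:series}, solves \eqref{eq:intro} by a convergent series whose order exceeds that of the coefficients by at most one. This gives the sharp orders $1$, $2$, $3$ in the three cases (Theorem~\ref{th:three}). For $d=1$ it extends Whittaker's theorem to all systems. As an application, the elliptic Ruijsenaars system of $d$ particles has $d!$ independent global meromorphic eigenfunctions, for arbitrary coupling and eigenvalues and with no smallness condition on the nome (Theorem~\ref{th:ruij}).

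The series is a Poincar\'e series \cite{Po}. The difficulty is that the poles of its terms can accumulate in $\C^d$. We remove this difficulty by showing that the matrices of \emph{all} shifts $s\mapsto s+\gamma$ have denominators of the form $D(s)D(s+\gamma)$, with one entire function $D$. The proof moves lattice paths away from the singularities. Related arguments for polynomial denominators occur in \cite{AP,KS}, and the special role of hyperplanes with integer normal vectors is known from the Ore--Sato theorem and \cite{Sa}. The existence of $D$ is in fact necessary and sufficient for solvability with arbitrary meromorphic coefficients (Theorem~\ref{th:criterion}).

\section{Holonomic rank}

Let $L\subset\C$ be a discrete subgroup. According as its rank is $0$, $1$ or $2$, we regard $\C/L$ as the additive group, the multiplicative group or an elliptic curve. Let $K_L$ be the field of rational functions on the algebraic group $(\C/L)^d$, viewed as meromorphic functions of $s\in\C^d$. Thus $K_0=\C(s)$, and $K_{\omega\Z}=\C(q^{s_1},\ldots,q^{s_d})$ with $q^{u}=e^{2\pi iu/\omega}$. The condition on periods is
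\begin{equation}\label{eq:nonres}
L\cap\Z=\{0\}.
\end{equation}
It always holds for $L=0$. For $L=\omega\Z$ it says that $q$ is not a root of unity, so $|q|=1$ is allowed.

For $n\ge0$ consider the ring
\[
\U_L=K_L(x_1,\ldots,x_n)\langle S_1^{\pm1},\ldots,S_d^{\pm1},\partial_1,\ldots,\partial_n\rangle ,
\]
where $S_i$ is the shift $s\mapsto s+e_i$ and $\partial_j=\partial/\partial x_j$. The \emph{holonomic rank} of a left ideal $I$ is $\rank(I)=\dim_{K_L(x)}\U_L/I$. For $L=0$ this is the definition in \cite{OT}. We write $\PP$ for the field of $\Z^d$-periodic meromorphic functions on $\C^d$.

Suppose that $0<r=\rank(I)<\infty$, and choose a basis $P_1=1,P_2,\ldots,P_r$ of $\U_L/I$. Expressing $S^\gamma P_k$ and $\partial_jP_k$ in this basis, we obtain a Pfaffian system
\begin{equation}\label{eq:pfaff}
F(s+\gamma,x)=M_\gamma(s,x)F(s,x)\quad(\gamma\in\Z^d),\qquad
\partial_jF=\Theta_j(s,x)F.
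\end{equation}
The map $f\mapsto(P_kf)_k$ is a bijection from the meromorphic solutions of $I$ to those of \eqref{eq:pfaff}. Since the operators $S_i,\partial_j$ commute, the differential part is integrable and
\begin{align}
M_{\gamma+\delta}(s)&=M_\gamma(s+\delta)M_\delta(s),\qquad M_0=1,\label{eq:cocycle}\\
\partial_jM_\gamma(s)&=\Theta_j(s+\gamma)M_\gamma(s)-M_\gamma(s)\Theta_j(s).\label{eq:compat}
\end{align}
A \emph{fundamental matrix} is a meromorphic $r\times r$ matrix solution $Y$ with $\det Y\not\equiv0$. If one exists, then $Y^{-1}F\in\PP^r$ for every solution $F$, so the solution space has dimension $r$ over $\PP$.

By a \emph{difference system} we mean any family $M=(M_\gamma)_{\gamma\in\Z^d}$ of meromorphic $r\times r$ matrices on $\C^d$ satisfying \eqref{eq:cocycle}. Note that $M_\gamma(s)^{-1}=M_{-\gamma}(s+\gamma)$.

An entire function $f$ has \emph{order $\le\rho$} if $\log|f(s)|\le C_\eps(1+|s|)^{\rho+\eps}$ for all $\eps>0$. A meromorphic function has order $\le\rho$ if it is a quotient of two such functions. For $d=1$ this is the usual Nevanlinna order. The notion is applied to matrices entry by entry. A \emph{denominator of order $\le\rho$} for $M$ is an entire function $\Delta\not\equiv0$ such that $\Delta$ and all $\Delta M_{\pm e_i}$ are entire of order $\le\rho$. It exists whenever the $M_{e_i}$ have order $\le\rho$.

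\section{Series solutions of difference equations}

\begin{definition}
Let $d\ge2$ and let $w\not\equiv0$ be entire on $\C^d$.
\begin{enumerate}
\item $w$ is \emph{thin} if the set of $a\in\Z^d$ for which $w(s)$ and $w(s+a)$ vanish on a common hypersurface lies within bounded distance of a subspace of $\R^d$ of codimension two.
\item $w$ is \emph{planar} if $w(s)=b(\ell(s))$, where $\ell$ is a linear form with coprime integer coefficients, and $b(u)$, $b(u+k)$ have no common zero for all but finitely many $k\in\Z$.
\end{enumerate}
A denominator of order $\le\rho$ is \emph{tame} if it is a finite product of thin and planar functions of order $\le\rho$. For $d=1$ every denominator is called tame.
\end{definition}

\begin{theorem}\label{th:series}
Let $M$ be a difference system with a tame denominator $\Delta$ of order $\le\rho$. Let $s^0$ be any point such that $\Delta$ has no zero on $s^0+\Z^d$. Then there are entire functions $D$ and $h$ such that
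\begin{equation}\label{eq:series}
Y(s)=\sum_{\gamma\in\Z^d}h(s+\gamma-s^0)\,D(s+\gamma)\,M_\gamma(s)^{-1}
\end{equation}
is a fundamental matrix of order $\le\rho+1$ with $Y(s^0)=1$. After multiplication by $D(s)$, the terms are entire and the series converges absolutely and locally uniformly on $\C^d$. The poles of $Y$ lie on integer translates of $\{\Delta=0\}$.
\end{theorem}

The proof has two parts. We first construct $D$, and then $h$.

\begin{definition}
An entire function $D\not\equiv0$ \emph{splits} $M$ if $D(s)D(s+\gamma)M_\gamma(s)$ is entire for every $\gamma\in\Z^d$.
\end{definition}

For $m\in\Z$ of either sign, $[0,m]$ denotes the set of integers between $0$ and $m$, ends included.

\begin{lemma}\label{lem:one}
Let $b\not\equiv0$ be entire of order $\le\rho$ on $\C$. There is an entire function $B\not\equiv0$ of order $\le\rho+1$, vanishing only at integer translates of zeros of $b$, such that
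\[
B(u)B(u+m)\Big/\prod_{k\in[0,m]}b(u+k)
\]
is entire for all $m\in\Z$. If the divisor of $b$ has a period $\omega\notin\R$, the divisor of $B$ can be chosen with this period.
\end{lemma}

\begin{proof}
Fix an $\R$-linear map $\lambda:\C\to\R$ with $\lambda(1)=1$, and with $\lambda(\omega)=0$ if $\omega$ is given. To each zero $c$ of $b$, counted with multiplicity, attach the points $c,c+1,c+2,\ldots$ if $\lambda(c)\ge0$, and the points $c,c-1,c-2,\ldots$ otherwise. An attached point $c\pm k$ satisfies $k\le|\lambda(c\pm k)|$. If it has modulus at most $R$, then $k$ and $|c|$ are $O(R)$. Hence there are $O(R^{\rho+1+\eps})$ such points. Let $B$ be the canonical product with the attached points as zeros. It has order $\le\rho+1$, and the assertion on $\omega$ is clear.

By symmetry we may suppose $m\ge0$. If $c=u+k$ with $0\le k\le m$, then $u+m$ or $u$ is attached to $c$. Summing over the zeros $c$ gives the divisibility.
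\end{proof}

\begin{lemma}\label{lem:split}
If $M$ has a tame denominator $\Delta$ of order $\le\rho$, then it is split by a function $D$ of order $\le\rho+1$ that vanishes only on integer translates of $\{\Delta=0\}$.
\end{lemma}

\begin{proof}
For $d=1$ the matrix $M_m(s)\prod_{k\in[0,m]}\Delta(s+k)$ is entire by \eqref{eq:cocycle}, and Lemma~\ref{lem:one} applies.

Let $d\ge2$. Let $\ell_1,\ldots,\ell_J$ be the forms occurring in the planar factors, taken up to sign. For each $j\ge1$ choose a basis $v^j_1,\ldots,v^j_d$ of $\Z^d$ with $\ell_j(v^j_i)=0$ for $i<d$ and $\ell_j(v^j_d)=1$. Put $v^0_i=e_i$. After replacing $\Delta$ by a finite product of its integer translates, we may suppose that all $\Delta M_{\pm v^j_i}$ are entire. The new $\Delta$ is again a product of thin and planar factors, say $N$ of them, with the same forms. Let $b_j(\ell_j(s))$ be the product of the planar factors belonging to $\ell_j$, and let $B_j$ be given by Lemma~\ref{lem:one} for $b_j$.

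For an irreducible hypersurface $Z\subset\C^d$ and one of the $N$ factors $w$, put
\[
T(w,Z)=\{c\in\Z^d\mid w(s+c)\text{ vanishes on }Z\}.
\]
If $c,c'\in T(w,Z)$, then $w(s)$ and $w(s+c'-c)$ both vanish on $Z+c$. So there is a number $R$, independent of $Z$, with the following properties.
\begin{itemize}
\item If $w$ is thin, $T(w,Z)$ lies within distance $R$ of an affine subspace of codimension two.
\item If $w$ is planar with form $\ell_j$, then $T(w,Z)$ lies within distance $R$ of an affine hyperplane parallel to $\ker\ell_j$. It is empty unless $\ell_j$ is constant on $Z$.
\end{itemize}
Fix an integer $m>dN(2R\sqrt d+1)$ and the box $X=\{0,\ldots,m-1\}^d$. At most $(2R\sqrt d+1)m^{d-1}$ points of $X$ lie within distance $R$ of a given affine hyperplane. Therefore $dN$ such neighborhoods cannot cover $X$.

Now fix $Z$ and $\gamma$. Let $j\ge1$ be the index for which $\ell_j$ is constant on $Z$, and let $j=0$ if there is none. Walk from $0$ to $\gamma$ along $d$ straight legs, the $i$-th of which repeats the step $v^j_i$ or the step $-v^j_i$. By \eqref{eq:cocycle}, $M_\gamma(s+a)$ is the ordered product of the matrices $M_v(s+a+p)$ over the steps $p\to p+v$ of this walk. Call $a\in\Z^d$ bad if $a+p\in T(w,Z)$ in one of the following cases:
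\begin{itemize}
\item $w$ is thin and $p$ is a point of the walk;
\item $w$ is planar and $p$ is a point of the first $d-1$ legs.
\end{itemize}
Each leg lies on a line, and for $j\ge1$ the first $d-1$ legs lie in $\ker\ell_j$. Hence the bad points lie within distance $R$ of a union of at most $dN$ affine hyperplanes. Choose $a\in X$ which is not bad.

If $j=0$, then $M_\gamma(s+a)$ has no pole along $Z$. If $j\ge1$, only the planar factors on the last leg contribute. The pole order along $Z$ is then at most the vanishing order of
\[
\prod_{k\in[0,\ell_j(\gamma)]}b_j\bigl(\ell_j(s+a)+k\bigr),
\]
and this product divides $B_j(\ell_j(s+a))\,B_j(\ell_j(s+\gamma+a))$. By \eqref{eq:cocycle} we also have
\[
M_\gamma(s)=M_a(s+\gamma)^{-1}\,M_\gamma(s+a)\,M_a(s).
\]
Let $\Delta_1$ be a finite product of translates of $\Delta$ such that $\Delta_1M_a^{\pm1}$ is entire for all $a\in X$, and put
\begin{equation}\label{eq:D}
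D(s)=\Delta_1(s)\prod_{j=1}^J\prod_{a\in X}B_j\bigl(\ell_j(s+a)\bigr).
\end{equation}
This function does not depend on $Z$ or $\gamma$, and $D(s)D(s+\gamma)M_\gamma(s)$ has no pole along $Z$. As $Z$ is arbitrary, this matrix is entire.
\end{proof}

We turn to the second part. Suppose that $M$ has a denominator $\Delta$ of order $\le\rho$, not necessarily tame, and that it is split by a function $D$ of order $\le\kappa$, where $\kappa\ge\rho+1$. Since $M_\gamma(s)^{-1}=M_{-\gamma}(s+\gamma)$, the matrices
\[
F_\gamma(s)=D(s)D(s+\gamma)M_\gamma(s)^{-1}
\]
are entire. Below, $C$ denotes constants that may depend on $\eps$ but not on $s$ or $\gamma$.

\begin{lemma}\label{lem:growth}
For every $\eps>0$ we have $\log\|F_\gamma(s)\|\le C(1+|s|+|\gamma|)^{\kappa+\eps}$.
\end{lemma}

\begin{proof}
Put $R=1+|s|+|\gamma|$. A monotone walk from $\gamma$ to $0$ by unit steps gives
\[
F_\gamma(u)=G(u)\Big/\prod_p\Delta(u+p),
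\]
with at most $dR$ points $p$, all satisfying $|p|\le|\gamma|$. Here $G$ is entire and $\log\|G(u)\|\le CR^{\kappa+\eps}$ for $|u-s|\le R$.

The mean of the subharmonic function $\log|\Delta|$ over the ball $|u|\le2R$ is at least its mean over the unit ball, which is finite. As $|\log|\Delta||=2\log^+|\Delta|-\log|\Delta|$, the mean of $|\log|\Delta||$ over $|u|\le2R$ is at most $CR^{\rho+\eps}$. This ball contains the ball of radius $R$ around $s+p$. So the mean of each $|\log|\Delta(u+p)||$ over $|u-s|\le R$ is at most $CR^{\rho+\eps}$. The sub-mean value inequality for $\log\|F_\gamma\|$ on $|u-s|\le R$ gives the claim.
\end{proof}

We need a factor that outweighs this growth in the real directions without raising the order. We obtain it from a variant of the classical infinite products of functions $(\sin u)/u$.

\begin{lemma}\label{lem:h}
Let $\kappa\ge1$, and let $\mu\ge0$ be a nondecreasing function on $[0,\infty)$ with $\mu(R)=O(R^{\kappa+\eps})$ as $R\to\infty$, for all $\eps>0$. There is an entire function $h$ on $\C^d$, with $h(0)=1$ and $h=0$ on $\Z^d\setminus\{0\}$, such that
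\[
\sum_{\gamma\in\Z^d}e^{\mu(|s|+|\gamma|)}\,|h(s+\gamma)|
\]
converges locally uniformly and is at most $\exp\bigl(C(1+|s|)^{\kappa+\eps}\bigr)$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Take an integer $m>\kappa$ and put
\[
H(u)=\prod_{i=1}^d\left(1-\Bigl(1-\frac{\sin^2u_i}{u_i^2}\Bigr)^m\right).
\]
Then $0\le H\le1$ on $\R^d$, and $H(u)=1+O(|u|^{2m})$ at the origin. We have
\begin{equation}\label{eq:H}
\log|H(u)|\le C\,|\im u|\,\min(1,|u|^{2m-1}).
\end{equation}
For $|u|\le1$ this follows from $|H(\re u)|\le1$ and the bound $O(|u|^{2m-1})$ on the gradient. For $|u|\ge1$ it follows from the Phragm\'en--Lindel\"of theorem, since each factor has exponential type $2m$ and is bounded by $1$ on $\R$. Each factor also tends to zero at infinity in horizontal strips. Hence there is $c\ge1$ such that
\begin{equation}\label{eq:small}
\log|H(u)|\le-1\qquad\text{if }|\im u|\le1,\ |u|\ge c.
\end{equation}
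Put $N_k=\lceil\mu(2^{k+2}c)+(2^{k+1}c)^\kappa\rceil$ and
\[
h(u)=\prod_{i=1}^d\frac{\sin\pi u_i}{\pi u_i}\ \prod_{k=0}^\infty H(2^{-k}u)^{N_k}.
\]
Let $0<\eps<1/2$. Since $N_k=O(2^{k(\kappa+\eps)})$ and $\kappa+\eps<2m$, the product defines an entire function. It has the required values on $\Z^d$.

Write $t=|u|$ and $y=|\im u|$. We sum \eqref{eq:H} over the factors. Since $0<\kappa-1+\eps<2m-1$, the sums over $2^k\le1+t$ and over $2^k>1+t$ are both dominated by geometric series, and we get
\begin{equation}\label{eq:h1}
\log|h(u)|\le Cy(1+t)^{\kappa-1+\eps}.
\end{equation}
If $t\ge2c\max(1,y)$, choose $k$ with $2^kc\le t<2^{k+1}c$. Then \eqref{eq:small} applies to $2^{-k}u$, and $N_k\ge\mu(2t)+t^\kappa$. Thus
\begin{equation}\label{eq:h2}
\log|h(u)|\le-\mu(2t)-t^\kappa+Cy(1+t)^{\kappa-1+\eps}.
\end{equation}

Now let $u=s+\gamma$ and $\sigma=1+|s|$, so that $y\le\sigma$. Suppose that $t\ge C_1\sigma^{1/(1-\eps)}$, where $C_1$ is a large constant. Then $|s|+|\gamma|\le2t$, the estimate \eqref{eq:h2} applies, and its last term is at most $t^\kappa/2$. The corresponding term of the series is at most $e^{-t^\kappa/2}\le e^{-|\gamma|/4}$. There remain $O(\sigma^{2d})$ terms, and by \eqref{eq:h1} each is at most $\exp\bigl(C\sigma^{(\kappa+\eps)/(1-\eps)}\bigr)$. Since $\eps$ is arbitrary, the lemma follows.
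\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:series}]
Take $D$ from Lemma~\ref{lem:split} and put $\kappa=\rho+1$. We have $D(s^0)\ne0$, and we normalize $D(s^0)=1$. By Lemma~\ref{lem:growth}, we may apply Lemma~\ref{lem:h} to
\[
\mu(R)=\sup\{\log^+\|F_\gamma(s)\| \;:\; |s-s^0|+|\gamma|\le R\}.
\]
Then $D(s)Y(s)=\sum_\gamma h(s+\gamma-s^0)F_\gamma(s)$ converges absolutely and locally uniformly to an entire matrix of order $\le\kappa$. At $s^0$ only the term $\gamma=0$ is nonzero, so $Y(s^0)=1$. Finally \eqref{eq:cocycle} gives
\[
M_\gamma(s+\delta)^{-1}=M_\delta(s)M_{\gamma+\delta}(s)^{-1}.
\]
Reindexing \eqref{eq:series}, we obtain $Y(s+\delta)=M_\delta(s)Y(s)$.
\end{proof}

The next theorem shows that splitting is exactly the condition for solvability. Its proof uses sheaves on the quotient, as Praagman \cite{Pr} did in one variable.

\begin{theorem}\label{th:criterion}
Let $M$ be any difference system on $\C^d$.
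\begin{enumerate}
\item $M$ has a fundamental matrix if and only if some entire function splits it.
\item If the $M_{e_i}$ have order $\le\rho$ and $\kappa\ge\rho+1$, then $M$ has a fundamental matrix of order $\le\kappa$ if and only if it is split by a function of order $\le\kappa$.
\item Let $\omega\notin\R$. If $M$ is $\omega\Z^d$-periodic and is split by a function with $\omega\Z^d$-periodic divisor, then it has an $\omega\Z^d$-periodic fundamental matrix.
\end{enumerate}
\end{theorem}

\begin{proof}
If $Y$ is a fundamental matrix, then $M_\gamma(s)=Y(s+\gamma)Y(s)^{-1}$. So a common entire denominator of $Y$ and $Y^{-1}$ splits $M$. This proves necessity in (1) and (2). Sufficiency in (2) is the preceding proof, with any $s^0$ such that $D(s^0)\ne0$.

For sufficiency in (1), let ${\mathcal E}\subset D^{-1}{\mathcal O}^r$ be the sheaf generated by the columns of all the matrices $D(s+\gamma)M_\gamma(s)^{-1}$. It has rank $r$. It is coherent, because an increasing sequence of coherent subsheaves of a coherent analytic sheaf is locally stationary \cite{GR}. The action $f(s)\mapsto M_\delta(s)^{-1}f(s+\delta)$ of $\Z^d$ permutes the generators. So ${\mathcal E}$ descends to a coherent sheaf on the Stein manifold $\C^d/\Z^d$. By Cartan's Theorem A it has $r$ generically independent sections, and these form a fundamental matrix.

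In (3), ${\mathcal E}$ is also invariant under translation by $\omega\Z^d$, and descends to the projective manifold $(\C/(\Z+\omega\Z))^d$. Its twist by a sufficiently ample line bundle is generated by global sections \cite{Se}. Choose $r$ generically independent sections and divide them by a nonzero section of the line bundle.
\end{proof}

\begin{theorem}\label{th:three}
Suppose that $L\cap\Z=\{0\}$, and let $\rho\in\{0,1,2\}$ be the rank of $L$. Every difference system with entries in $K_L$ has a fundamental matrix of order $\le\rho+1$ given by the series \eqref{eq:series}. Moreover:
\begin{enumerate}
\item If $L=0$, it has a fundamental matrix $Y$ of order $\le1$ such that $gY$ is entire for some nonzero polynomial $g$.
\item If $\omega\in L\setminus\R$, it has a fundamental matrix that is a single-valued meromorphic function of $(e^{2\pi is_j/\omega})_j\in(\C^*)^d$.
\end{enumerate}
\end{theorem}

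\begin{proof}
Let $G=(\C/L)^d$ and let $\pi:\C^d\to G$ be the projection. For a prime divisor $Z$ on $G$, the pull-back $\pi^*Z$ is the divisor of an entire function $w_Z$ of order $\le\rho$. In the three cases, $w_Z$ is a polynomial, a Laurent polynomial in exponentials, or a theta function. Every nonzero element of $K_L$ is a product of integer powers of such functions and the exponential of a polynomial of degree $\le\rho$. Hence the system has a denominator of order $\le\rho$ that is a finite product of functions $w_Z$. We show that it is tame, for which we may assume $d\ge2$.

The functions $w_Z(s)$ and $w_Z(s+a)$ vanish on a common hypersurface exactly when $a$ belongs to the group
\[
\Lambda=\{a\in\Z^d\mid Z+\pi(a)=Z\}.
\]
If $\Lambda$ has rank at most $d-2$, then $w_Z$ is thin. Otherwise, after a change of coordinates in $GL_d(\Z)$, there is $k\ge1$ with $ke_1,\ldots,ke_{d-1}\in\Lambda$. By \eqref{eq:nonres} the image of $k\Z$ in the curve $\C/L$ is infinite, hence Zariski dense. So $Z=(\C/L)^{d-1}\times\{c\}$. We may then take $w_Z=b(s_d)$, where $b$ has zero set $c+L$. This function is planar, again by \eqref{eq:nonres}. Thus Theorem~\ref{th:series} applies.

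If $L=0$, then $\Delta_1$ and the $b_j$ in the proof of Lemma~\ref{lem:split} are polynomials. Each $B_j$ divides a finite product of functions $\sin^2\pi(u-c)$. Multiplying $Y$ by finitely many periodic factors $\sin^2\pi(\ell_j(s)-c)$ cancels all factors of \eqref{eq:D} except $\Delta_1$. For $d=1$ it cancels all of $D$. This proves (1).

In (2), all the $w_Z$ have $\omega\Z^d$-periodic divisors. By the last assertion of Lemma~\ref{lem:one}, $D$ can be chosen with this property too, and Theorem~\ref{th:criterion}(3) applies.
\end{proof}

One consequence is that every closed Wilf--Zeilberger form of degree one and finite rank has a meromorphic potential.

\begin{corollary}
Suppose that $L\cap\Z=\{0\}$. Let $\varphi_1,\ldots,\varphi_d$ be meromorphic functions on $\C^d$ whose integer translates span a finite-dimensional space over $K_L$. If $(S_i-1)\varphi_j=(S_j-1)\varphi_i$ for all $i,j$, then there is a meromorphic function $\Phi$ with $(S_i-1)\Phi=\varphi_i$ for all $i$.
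\end{corollary}

\begin{proof}
Let the column $F$ list a basis of this space, of dimension $r$. Write $S_iF=M_{e_i}F$ and $\varphi_i=c_iF$. The matrices
$\left(\begin{smallmatrix}1&c_i\\0&M_{e_i}\end{smallmatrix}\right)$
define a difference system over $K_L$. By Theorem~\ref{th:three}, its solution space has dimension $r+1$ over $\PP$, and that of $M$ has dimension $r$. The projection from the first to the second has kernel $\PP$, so it is surjective. Lift $F$ to a solution $(\Phi,F)$.
\end{proof}

\section{Differential-difference equations}

\begin{theorem}\label{th:main}
Suppose that $L\cap\Z=\{0\}$, and let $I\subset\U_L$ be a left ideal of finite holonomic rank. There is a proper algebraic subset $\Sigma\subset\C^n$ such that the following holds for every simply connected domain $\Omega\subset\C^n\setminus\Sigma$.

The meromorphic solutions of $I$ on $\C^d\times\Omega$ form a vector space of dimension $\rank(I)$ over $\PP$, and $I$ is the annihilator of this space. If $L=0$, the space has a basis of the form $f_1/g,\ldots,f_r/g$, where the $f_k$ are holomorphic on $\C^d\times\Omega$ and $g\in\C[s,x]$.
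\end{theorem}

\begin{proof}
We may assume $r=\rank(I)>0$. Let $Q\in K_L[x]$ be a common denominator of the entries of the matrices $M_{\pm e_i}$ and $\Theta_j$ in \eqref{eq:pfaff}. For $L=0$ we take $Q$ and the numerators in $\C[s,x]$. Let $\Sigma$ be the set of $x$ for which $Q(\cdot,x)$ is the zero element of $K_L$. It is a proper algebraic subset. For $x\notin\Sigma$ the matrices $M_\gamma(\cdot,x)$ are defined and form a difference system over $K_L$. Fix $x^0\in\Omega$.

We first solve the differential equations near an arbitrary point $(s^1,x^1)$ of $\C^d\times\Omega$, even if it is a pole of some $\Theta_j$. The image of $s^1+\Z^d$ in $(\C/L)^d$ is a product of infinite sets, hence Zariski dense. Therefore all $\Theta_j$ are holomorphic at $(s^1+\gamma,x^1)$ for some $\gamma$. Near this point the integrable system $\partial_jW=\Theta_jW$, with parameter $s$, has a holomorphic invertible solution $W$. By \eqref{eq:compat},
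\[
V(s,x)=M_\gamma(s,x)^{-1}W(s+\gamma,x)
\]
is an invertible meromorphic solution of $\partial_jV=\Theta_jV$ on a polydisc around $(s^1,x^1)$. Its restriction to $x=x^1$ is defined and invertible. Every other local meromorphic solution is $V$ times a meromorphic function of $s$ alone.

Thus, for fixed $s^1$, the germs of meromorphic solutions at the points of $\{s^1\}\times\Omega$ form a locally constant sheaf on $\Omega$. This sheaf is constant, since $\Omega$ is simply connected. So the germ $U$ at $(s^1,x^0)$ normalized by $U(s,x^0)=1$ continues uniquely along $\{s^1\}\times\Omega$. Continuation along a given path uses finitely many of the polydiscs above, and the same polydiscs perform the continuation for all $s$ near $s^1$. Hence these germs patch to an invertible meromorphic matrix $U$ on $\C^d\times\Omega$ with
\[
\partial_jU=\Theta_jU,\qquad U(s,x^0)=1.
\]
By \eqref{eq:compat}, the matrices $M_\gamma(s,x)U(s,x)$ and $U(s+\gamma,x)M_\gamma(s,x^0)$ satisfy the same differential equations. They agree at $x=x^0$, so they are equal.

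Let $Y_0$ be a fundamental matrix of $M(\cdot,x^0)$ given by Theorem~\ref{th:three}. The equality just proved shows that
\[
Y(s,x)=U(s,x)Y_0(s)
\]
is a fundamental matrix of \eqref{eq:pfaff}. This gives the dimension. If an operator congruent to $\sum c_kP_k$ modulo $I$ annihilates all solutions, then $(c_1,\ldots,c_r)Y=0$. So all $c_k$ vanish and the operator lies in $I$.

Finally let $L=0$. Choose $Y_0$ and a nonzero polynomial $g_0$ such that $g_0Y_0$ is entire. Let $O$ be the Zariski open subset of $\C^d\times(\C^n\setminus\Sigma)$ where $g_0(s)Q(s,x^0)Q(s,x)\ne0$. If $(s,x)\in O$ and $x\in\Omega$, we can join $x^0$ to $x$ by a path in $\Omega$ on which $Q(s,\cdot)\ne0$. Hence $U$ and $Y$ are holomorphic at $(s,x)$. The integer translates of $O$ cover $\C^d\times(\C^n\setminus\Sigma)$. By the Noetherian property, finitely many translates $O-(\gamma,0)$ suffice. Let $g$ be a common denominator of $M_\gamma^{-1}$ for these $\gamma$. The identities $Y(s,x)=M_\gamma(s,x)^{-1}Y(s+\gamma,x)$ show that $gY$ is holomorphic.
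\end{proof}

For the ${\mathcal A}$-hypergeometric system, whose rank is $\vol(A)$ by \cite{OT}, the theorem gives $\vol(A)$ independent solutions on all of $\C^d\times\Omega$. The next two examples show that the growth bound and the hypotheses cannot be improved in general.

\begin{example}
The orders in Theorem~\ref{th:three} are optimal. Let $d=1$. According as $\rho=0,1,2$, let $a(s)$ be $s$, $1-e^{2\pi is/\omega}$, or $\wp(s)-\wp(c)$ with $c\notin L+\Z$. Let $y\not\equiv0$ be a meromorphic solution of $y(s+1)=a(s)y(s)$. For each $l\in L$, the vanishing order of $y$ is constant on $\{l,l-1,\ldots\}$ and on $\{l+1,l+2,\ldots\}$, and the two constants differ. So the number of zeros and poles of $y$ in $|s|\le R$ is at least a positive multiple of $R^{\rho+1}$ for large $R$. Hence $y$ has order at least $\rho+1$.
\end{example}

\begin{example}\label{ex:fail}
Let $d\ge2$. If \eqref{eq:nonres} fails, then $K_L$ contains a nonconstant $1$-periodic function $a(s_2)$ with a zero $c$. The rank one system
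\[
y(s+e_1)=a(s_2)y(s),\qquad y(s+e_j)=y(s)\quad(j\ge2)
\]
has no nonzero meromorphic solution, because $y(s+e_1)$ and $y(s)$ have the same order along $s_2=c$. For the same reason $y(s+e_1)=s_2y(s)$ has none, so finiteness of the rank is also needed in Theorem~\ref{th:main}.

Tameness in Theorem~\ref{th:series} cannot be replaced by the condition that no singular hypersurface is invariant under a nonzero shift. Consider
\[
y(s+e_1)=y(s),\qquad y(s+e_2)=\bigl(1-e^{2\pi i(s_1+\sqrt2s_2)}\bigr)y(s).
\]
The order of a nonzero solution along $s_1+\sqrt2s_2=m+\sqrt2k$, for $m,k\in\Z$, would take one value for all $k\le0$ and another for all $k\ge1$. Both families of hyperplanes accumulate, so there is no such solution.
\end{example}

We finish with the elliptic Ruijsenaars system. Let $d\ge2$, $0<|p|<1$ and $q,t\in\C^*$, and fix a value of $\log q$ to define $q^u$. Put $\theta(z)=\prod_{k\ge0}(1-p^kz)(1-p^{k+1}/z)$ and $e_J=\sum_{i\in J}e_i$. Ruijsenaars \cite{Ru} proved that the operators
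\[
H_k=\sum_{\substack{J\subset\{1,\ldots,d\}\\|J|=k}}\ \prod_{i\in J,\ j\notin J}
\frac{\theta(tq^{s_i-s_j})}{\theta(q^{s_i-s_j})}\ S^{e_J},\qquad k=1,\ldots,d,
\]
commute with each other. The operator $H_d$ is a pure shift, so its eigenvalue is necessarily nonzero.

\begin{theorem}\label{th:ruij}
Suppose that $q^k\notin p^{\Z}$ for all integers $k\ne0$. For any $E_1,\ldots,E_d\in\C$ with $E_d\ne0$, the meromorphic solutions on $\C^d$ of
\[
H_k\psi=E_k\psi,\qquad k=1,\ldots,d,
\]
form a space of dimension $d!$ over $\PP$. This space has a basis of symmetric functions of order $\le3$. If $|q|\ne1$, it also has a basis of single-valued meromorphic functions of $(q^{s_1},\ldots,q^{s_d})\in(\C^*)^d$.
\end{theorem}

\begin{proof}
The functions $\theta(q^{m+s_i-s_j})$ and $\theta(tq^{m+s_i-s_j})$, for $m\in\Z$ and $i\ne j$, have order $\le2$. They are planar by the assumption on $q$. Let ${\mathcal R}$ be the $\C$-algebra generated by them and their inverses, and put ${\mathcal D}=\bigoplus_{\mu\in\Z^d}{\mathcal R}S^\mu$. We claim that ${\mathcal D}/\sum_k{\mathcal D}(H_k-E_k)$ is free of rank $d!$ over ${\mathcal R}$. We use the descent basis of \cite{St,GS}.

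For a permutation $w$ put $J_k(w)=\{w(1),\ldots,w(k)\}$. Let $\lambda_w=\sum e_{J_k(w)}$, the sum being over the descents $k$ of $w$, that is, over $w(k)>w(k+1)$. Every $\mu\in\Z^d$ has a unique expression
\[
\mu=\lambda_w+\sum_{k=1}^dm_ke_{J_k(w)},\qquad m_1,\ldots,m_{d-1}\in\Z_{\ge0},\quad m_d\in\Z .
\]
Indeed, $w$ must list the indices by decreasing $\mu_i$, with ties in increasing order. Put $P_\mu=S^{\lambda_w}H_1^{m_1}\cdots H_d^{m_d}$.

The exponents $\mu'$ in the expansion of $P_\mu$ arise from $\mu$ by replacing each of the $m_k$ copies of $J_k(w)$, for $k<d$, by an arbitrary set of size $k$. We have $e_J\cdot e_{J'}\le\min(|J|,|J'|)$, with equality exactly for nested sets. Hence $|\mu'|\le|\mu|$ in the Euclidean norm. Equality holds only if the chosen sets, together with the $J_k(w)$ at the descents, form a chain. Since $w$ increases between descents, each set $J$ of size $k$ in such a chain satisfies $e_J\le e_{J_k(w)}$ lexicographically. In that case $\mu'\le\mu$ lexicographically, with equality only for the original choice of sets.

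Order $\Z^d$ by norm, and lexicographically for equal norms. Each element has finitely many predecessors, and we have shown that $P_\mu$ is a unit of ${\mathcal R}$ times $S^\mu$ plus lower terms. So the $P_\mu$ form an ${\mathcal R}$-basis of ${\mathcal D}$. As the $H_k$ commute, the $d!$ operators $S^{\lambda_w}$ form a basis of the quotient. This proves the claim.

As in Section 2, the eigenvalue problem is therefore equivalent to a difference system of size $d!$ with entries in ${\mathcal R}$. This system has a tame denominator of order $\le2$. Theorem~\ref{th:series} gives a basis $\psi_1,\ldots,\psi_{d!}$ of solutions of order $\le3$.

The operators $H_k$ are symmetric, and the $d!$ permutations of the periodic function $\chi=\sum_jj\,e^{2\pi is_j}$ are distinct. By the Vandermonde determinant, the symmetric solutions $\sum_ww(\chi^m\psi_i)$, $0\le m<d!$, span the same space over $\PP$. They contain the required symmetric basis.

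If $|q|\ne1$, then $\omega=2\pi i/\log q$ is not real, and all elements of ${\mathcal R}$ are $\omega\Z^d$-periodic. The last assertion follows from Lemmas~\ref{lem:one} and~\ref{lem:split} and Theorem~\ref{th:criterion}(3), as in the proof of Theorem~\ref{th:three}.
\end{proof}

Theorem~\ref{th:ruij} concerns the analytic eigenvalue problem. It does not determine which eigenvalues belong to the Hilbert space spectrum.

\end{document}
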